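\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\BH}{\mathbf H}
\newcommand{\BR}{\mathbf R}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\YY}{\mathbb Y}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CX}{\mathcal X}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\ST}{\mathsf T}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
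\numberwithin{equation}{section}

\begin{document}
\title[From a flat surface to a splash]{From a flat surface to a splash in two-dimensional viscous free surface flows of infinite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations for a plane fluid of infinite depth with a free surface. For every viscosity, gravity and surface tension, we find a smooth initial velocity of arbitrarily small energy for which an exactly flat surface overturns and touches itself in finite time. No external force is applied. The velocity is a sum of small flows at widely separated scales. The finest one raises two low bumps, and the others compress the surface until the bumps collide. The proof combines exact solutions of the quasi-stationary problem with a stability estimate that is uniform in the ratio of the scales.
\end{abstract}
\maketitle

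\section{Introduction}

Let $\Omega(t)\subset\BR^2$ be the region filled by a viscous incompressible fluid at time $t$, and let $\Gamma(t)$ be its boundary. The velocity $v(y,t)$ and the reduced pressure $\mathfrak q(y,t)$ satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
V_\Gamma&=v\cdot n&&\text{on }\Gamma(t),\\
\pd_tv+(v\cdot\nabla)v&=\mu\Delta v-\nabla\mathfrak q&&\text{in }\Omega(t),\\
\dv v&=0&&\text{in }\Omega(t),\\
(\mu\mathbf D(v)-\mathfrak qI)n+c_gy_2n&=c_\sigma\kappa n&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}
Here $n$, $V_\Gamma$ and $\kappa n$ are the outer unit normal, the normal velocity and the curvature vector of $\Gamma(t)$, and $\mathbf D(v)=\nabla v+\nabla v^\ST$. The constants $\mu>0$, $c_g\ge0$ and $c_\sigma\ge0$ measure viscosity, gravity and surface tension. We start from a flat surface:
\begin{equation}\label{IC}
\Omega(0)=\BH:=\{y\in\BR^2:y_2<0\},\qquad v|_{t=0}=u_0 .
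\end{equation}

We recall what is known. In finite depth, small data give global solutions; see Beale \cite{B}, Guo and Tice \cite{GT} and Wang \cite{W}. Saito and Shibata \cite{SS} proved the corresponding theorem in infinite depth, with $c_g,c_\sigma>0$, in dimensions $N\ge3$. For $c_g=c_\sigma=0$ there are small data results in critical Besov spaces \cite{DHMT,OS}. In these works the surface stays close to a horizontal plane.

On the other hand, a free surface can touch itself while remaining smooth. Such \emph{splash} singularities were constructed for water waves by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{C13} and by Coutand and Shkoller \cite{CS14}. Both groups then treated viscous fluids with $c_\sigma=0$ \cite{C19,CS19}, and Giga and Gu \cite{GG} recently treated $c_\sigma>0$. These results are the closest to ours. They are local in nature: the initial surface is already close to a self-touching one. Whether a splash can develop from a \emph{graph} was raised for water waves, with numerical evidence, in \cite{C13,C14}. We know of no earlier proof that this happens for \eqref{NS}.

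We prove that it happens even if the initial graph is a straight line and the initial energy is arbitrarily small (Theorem \ref{thm:orig}). In a fixed half-plane, every smooth velocity of finite energy produces a global smooth flow. With a free surface, smallness of the energy does not prevent breakdown, although the energy is scale invariant in two dimensions.

Gravity and surface tension are negligible at small scales, so the main case is $c_g=c_\sigma=0$. The construction has three ingredients.
\begin{enumerate}
\item A small flow dies out and leaves behind a slightly deformed fluid.
\item Add a flow of much larger scale, which stretches the surface at the origin by a factor $\lambda(t)$. The small deformation then evolves by the quasi-stationary Stokes equations, driven by the strain at infinity. We justify this for large deformations and large strains.
\item The quasi-stationary problem can be solved by conformal mapping. One choice of small flow multiplies $\lambda$ by $1-\ep$, and repeating it makes $\lambda$ as small as we like. Another choice produces a self-overlap once $\lambda$ is small.
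\end{enumerate}

Several ideas are borrowed. Building a large Lagrangian deformation from many small contributions, and using it to amplify a finer perturbation, is the strategy of Bourgain and Li \cite{BL} for the Euler equations. The exact solvability in (3) is due to Hopper \cite{H} and Richardson \cite{R}; see also \cite{HR,TV}. Our invariant is a repackaging of the conserved quantities of Cummings, Howison and King \cite{CHK}. We also use Angenent's parameter trick \cite{A} and a Cauchy--Kovalevskaya norm in the style of Caflisch \cite{Ca}.

Section \ref{s:main} states the results, and Section \ref{s:pre} collects product estimates. Section \ref{s:lin} contains the linear theory. Ingredients (1), (3) and (2) are developed in Sections \ref{s:sol}, \ref{s:qs} and \ref{s:ins}, respectively. The last two sections prove the theorems.

\section{Main results}\label{s:main}

\subsection{The transformed problem}
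A change of the time unit makes $\mu=1$. Let $X(\alpha,t)$, $\alpha\in\BH$, be the particle trajectories, and let $u=\pd_tX$, $p=\mathfrak q\circ X$ and $C=\cof\nabla X$. Put
\[
\Sigma_C(w,q)=(\nabla w\,C^\ST+C\,\nabla w^\ST-qI)C .
\]
Then \eqref{NS}--\eqref{IC} becomes
\begin{equation}\label{LNS}
\left\{\begin{aligned}
&\pd_tu=\dv\Sigma_C(u,p),\qquad C:\nabla u=0&&\text{in }\BH,\\
&\Sigma_C(u,p)e_2=c_\sigma\pd_1\big(\pd_1X/|\pd_1X|\big)-c_gX_2Ce_2&&\text{on }\pd\BH,\\
&X|_{t=0}=\alpha,\qquad u|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
Solutions satisfy $\det\nabla X=1$, but the system makes sense whether or not $X(\cdot,t)$ is injective. In two dimensions $\cof$ is linear. The rows of the cofactor matrix of a gradient are divergence free, so $C:\nabla w=\dv(C^\ST w)$. We abbreviate
\[
\CF(X,p)=\big(\pd_tu-\dv\Sigma_C(u,p),\ \Sigma_C(u,p)e_2|_{\pd\BH},\ C:\nabla u\big).
\]
The equations with $c_g=c_\sigma=0$ then read $\CF(X,p)=0$.

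\subsection{Notation}
The norm of $L_2(\BH)$ is $\|\cdot\|$, and $\jt=\sqrt{1+t^2}$. The Dirichlet Laplacian on $\BH$ is $\Delta_D$, and $\dot H^1_0$ is its homogeneous energy space. We fix $\delta=1/8$. We use the spaces
\[
L=\{b:b,\pd_1b\in L_2\},\quad W=\{b:b,\nabla b\in L\},\quad M=\{b\in L_\infty:\nabla b\in L\}
\]
with their natural norms. A vector field is \emph{symmetric} if it commutes with the reflection $\alpha_1\mapsto-\alpha_1$.

\subsection{Self-overlap for the transformed problem}

\begin{thm}\label{thm:lag}
Let $c_g,c_\sigma\ge0$ and $\ep_0>0$. There are $S\in(0,\ep_0)$, a solenoidal field $u_0\in H^\infty(\BH)^2$ with $\|u_0\|\le\ep_0$, and a solution of \eqref{LNS} on $[0,S]$ with the following properties.
\begin{enumerate}
\item $\pd_1^k\pd_tu,\ \pd_1^k\nabla p\in L_2(0,S;L)$ and $\pd_1^k(u,\nabla u)\in L_2(0,S;W)$ for all $k\ge0$.
\item $X(\cdot,S)$ takes the same value at two distinct points of $\BH$.
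\end{enumerate}
\end{thm}

\subsection{Splash for the original problem}

\begin{thm}\label{thm:orig}
Let $\mu>0$, $c_g,c_\sigma\ge0$ and $\ep_0>0$. There are $T_*\in(0,\ep_0)$, a solenoidal field $u_0\in H^\infty(\BH)^2$ with $\|u_0\|\le\ep_0$, and a solution of \eqref{NS}--\eqref{IC} on $[0,T_*)$ with the following properties.
\begin{enumerate}
\item The solution is strong up to time $T_*$:
\[
\int_0^{T_*}\Big(\|v\|_{H^2(\Omega(t))}^2+\|(\pd_tv,\nabla\mathfrak q)\|^2_{L_2(\Omega(t))}+\|\nabla v\|^2_{L_\infty(\Omega(t))}\Big)dt<\infty .
\]
\item For $t<T_*$, $\Gamma(t)$ is a smooth embedded curve. Its curvature and all derivatives of its curvature are bounded uniformly in $t$.
\item As $t\uparrow T_*$, $\Gamma(t)$ converges to a smooth immersed curve on which two distinct points coincide and have opposite normals.
\end{enumerate}
\end{thm}

\begin{rmk}
The velocity $u_0$ is large in norms that control its gradient, so there is no conflict with the small data theory. Adding dummy horizontal variables gives a splash from a flat surface in every dimension $N\ge3$, for flows periodic in the added variables. We do not prove a finite energy version for $N\ge3$, and the method says nothing about inviscid flows.
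\end{rmk}

\section{Preliminaries}\label{s:pre}

\subsection{Products in space}
The one-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
\|b\|^2_{L_{2,\alpha_2}L_{\infty,\alpha_1}}\lesssim\|b\|\|\pd_1b\|,\qquad
\|b\|^2_{L_{\infty,\alpha_2}L_{2,\alpha_1}}\lesssim\|b\|\|\pd_2b\|.
\end{equation}

\begin{lem}\label{lem:M}
\begin{enumerate}
\item $M$ is a Banach algebra whose bounded sets are uniformly equicontinuous, and $L$, $W$ are modules over $M$. Moreover $W\subset M\cap L_4$ and $\|b\|_M\lesssim\|b\|_{L_4}+\|\nabla b\|_L$.
\item If $b\in M$ and $R\ge1$, then $\|b(\cdot/R)\|_M\le\|b\|_M$. For $G\in W$, $(b(\cdot/R)-b(0))G\to0$ in $W$ as $R\to\infty$.
\item Let $\nabla\xi\in W$. Let $\chi_R$ be a standard radial cutoff at radius $R$, and let $c_R$ be the mean of $\xi$ over $\BH\cap\{R<|\alpha|<2R\}$. Then $\xi^R=\chi_R(\xi-c_R)$ has compact support, and $\nabla\xi^R\to\nabla\xi$ in $W$, uniformly for $\nabla\xi$ in compact sets.
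\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) follows from \eqref{sob} and Leibniz' rule. For (2), note that $\|\nabla b\|$ is dilation invariant and $\|\pd_1\nabla b\|$ decreases under dilation. For the limit we may take $G$ compactly supported, and on compact sets $b(\cdot/R)-b(0)$ tends to zero in the local norm of $M$. Assertion (3) follows from Poincar\'e's inequality on the half-annulus.
\end{proof}

\subsection{Products in time}
Functions on $(0,t_1)$, $t_1\le\infty$, are extended by zero to $t<0$. Let $\LL=L_2(0,t_1;L)$ and
\[
[G]^2=\iint_{t,t'<t_1}\frac{\|G(t)-G(t')\|_L^2}{|t-t'|^2}\,dt\,dt',\qquad
\|G\|_\YY=[G]+\|\jt^{-1/2}G\|_{L_2(W)} .
\]
Separating the cases $|t-t'|\le t/2$ and $|t-t'|>t/2$ gives
\begin{equation}\label{hardy}
\|t^{-1/2}G\|_\LL\le[G]\lesssim\|t^{-1/2}G\|_\LL+\|t^{1/2}\pd_tG\|_\LL .
\end{equation}
If $G$ vanishes before time $t_0$, the first inequality holds with $t-t_0$ in place of $t$.

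The solution space $\EE$ consists of the pairs $(w,q)$ with
\[
w(0)=0,\quad \pd_tw\in\LL,\quad\nabla w\in\YY,\quad q=q_1+q_2,\quad q_1\in\YY,\quad\nabla q_2\in\LL,\quad q_2|_{\pd\BH}=0 .
\]
The data space $\FF$ consists of the triples $(f-\dv G,\ Ge_2|_{\pd\BH},\ g)$ with
\[
f\in\LL,\quad G,g\in\YY,\quad g=\dv H,\quad H(0)=0,\quad\pd_tH\in\LL .
\]
Both are normed by the infimum over all representations. Their elements extend beyond $t_1$ with uniformly bounded norm: reflect at $t_1$ and cut off before $3t_1/2$.

\begin{lem}\label{lem:mult}
Let $\|a\|_*=\sup_t\|a\|_M+\|t^{1/2}\pd_ta\|_{L_2(M)}$. Multiplication by $a$ has norm $\lesssim\|a\|_*$, uniformly in $t_1$, on $\LL$, on $\YY$, and on $\{H:H(0)=0,\ \pd_tH\in\LL\}$.
\end{lem}

\begin{proof}
For the last space use $\|H(t)\|_L\le t^{1/2}\|\pd_tH\|_\LL$. The norm $[\cdot]$ is the interpolation norm halfway between that space and $\LL$. The remaining bounds follow from Lemma \ref{lem:M}.
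\end{proof}

For $C=\cof\nabla X$ put
\[
\CL_C(w,q)=\big(\pd_tw-\dv\Sigma_C(w,q),\ \Sigma_C(w,q)e_2|_{\pd\BH},\ C:\nabla w\big).
\]
The part $q_2$ of the pressure contributes only the force $C\nabla q_2$. Hence $\CL_C:\EE\to\FF$ is bounded, and it is a polynomial in $\nabla X$ with respect to $\|\cdot\|_*$.

\section{Linear theory}\label{s:lin}

\subsection{Admissible configurations}

\begin{dfn}
Let $K,T\ge1$. A time independent map $X$ is $(K,T)$-admissible if $\|\nabla X\|_M\le K$, $\det\nabla X\ge1/K$, and the following hold for every $k\ge T^{-1/2}$.
\begin{enumerate}
\item[(a)] $\|\nabla w\|\le K(\|\nabla wC^\ST+C\nabla w^\ST\|+k\|w\|)$ for $w\in H^1$.
\item[(b)] If $g=\dv H$ with $g,H\in L_2$, there is $\varphi$ with $C:\nabla\varphi=g$ and $\|\nabla\varphi\|+k\|\varphi\|\le K(\|g\|+k\|H\|)$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:adm}
Let $\|\nabla Y\|_M\le K_0$ and $\det\nabla Y=1$, and let $\mathcal B$ be a relatively compact subset of $W$. Suppose $X=\sqrt T\,Y(\cdot/\sqrt T)+\xi$ with $\nabla\xi\in\mathcal B$ and $\det\nabla X\ge1/2$. Then $X$ is $(K,T)$-admissible, with $K$ depending only on $K_0$ and $\mathcal B$.
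\end{lem}

\begin{proof}
Suppose first $k\ge1$. Then (a) follows from Korn's inequality by freezing $C$ on small squares. For (b), let $\Phi=\nabla\Delta_D^{-1}g$, so that $\|\Phi\|\le\|H\|$ and $\|\nabla\Phi\|\lesssim\|g\|$. Take $\varphi=C^{-\ST}\Phi$. By \eqref{sob}, $\|\nabla\varphi\|\lesssim\|\Phi\|_{H^1}$. By scaling, this also settles the case $\xi=0$ for all $k\ge T^{-1/2}$.

Now let $k\le1$. By Lemma \ref{lem:M}(3), write $\xi=\xi_1+\xi_2$ with $\xi_1$ supported in $B_R=\{|\alpha|<R\}$ and $\|\nabla\xi_2\|_{L_\infty}\le\epsilon$. Here $\epsilon$ is small in terms of $K_0$, and $R=R(\mathcal B,\epsilon)$.

Put $e=\|\nabla wC^\ST+C\nabla w^\ST\|$. The case $\xi=0$ gives
\[
\|\nabla w\|\lesssim e+k\|w\|+\|\nabla w\|_{L_2(B_R\cap\BH)} .
\]
Let $R'>R$. The map $X$ is bi-Lipschitz on small squares, so Korn's inequality on a chain of such squares gives a constant skew matrix $J$ with
\[
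\|\nabla w(\nabla X)^{-1}-J\|_{L_2(B_{R'}\cap\BH)}\le C(R')e .
\]
Thus $R'|J|\lesssim\|\nabla w\|+C(R')e$, and
\[
\|\nabla w\|_{L_2(B_R\cap\BH)}\lesssim(R/R')\|\nabla w\|+C(R')e .
\]
A large $R'$ proves (a).

For (b), let $\varphi_1$ be the solution for $\xi=0$. Then
\[
C:\nabla\varphi_1=g+g_1+\dv\big((\cof\nabla\xi_2)^\ST\varphi_1\big),\qquad g_1=\cof\nabla\xi_1:\nabla\varphi_1 .
\]
Since $g_1$ is supported in $B_R$, the field $\varphi_2=C^{-\ST}\nabla\Delta_D^{-1}g_1$ satisfies $C:\nabla\varphi_2=g_1$ and $\|\varphi_2\|_{H^1}\le C(R)\|\nabla\varphi_1\|$. So $\varphi_1-\varphi_2$ solves the equation up to the last term above. That term has size $O(\epsilon)(\|g\|+k\|H\|)$ in the norm of the data, with a constant independent of $R$. A Neumann series finishes the proof.
\end{proof}

\subsection{Maximal regularity}

\begin{lem}\label{lem:mr}
Let $X$ be $(K,T)$-admissible and $t_1\le ST$. Then $\CL_C:\EE\to\FF$ is an isomorphism, and $\|\CL_C^{-1}\|$ depends only on $K$ and $S$. The solution vanishes as long as the data do. For $C=I$ this holds for all $t_1\le\infty$ with an absolute constant.
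\end{lem}

\begin{proof}
Properties (a) and (b) are stable under small uniform perturbations of $\nabla X$. By mollification we may therefore assume that $X$ is smooth, provided our estimates depend only on $K$ and $S$.

\textbf{Step 1.} Extend the data and take the Laplace transform, with variable $z$, $\re z\ge1/T$. Put $k=|z|^{1/2}$ and give $H^1$ the norm $\|\nabla w\|+k\|w\|$. By (a), the form $z(w,\varphi)+(\Sigma_C(w,0),\nabla\varphi)$ is coercive. By (b), the map $w\mapsto C:\nabla w$ has a bounded right inverse on the space normed by $\|g\|+k\inf\|H\|$. The dual of that space is $L_2+\dot H^1_0$. A saddle point problem with a coercive form and a surjective constraint is uniquely solvable, with bounds depending only on these constants \cite{Br}. Hence
\begin{equation}\label{res}
k^2\|w\|+k\|\nabla w\|+k\|q_1\|+\|\nabla q_2\|\lesssim\|f\|+k\|G\|+k\|g\|+k^2\|H\| .
\end{equation}
By the spectral theorem we may take $q_2=z(z-\Delta_D)^{-1}q$. This makes the splitting holomorphic in $z$.

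\textbf{Step 2.} Apply \eqref{res} to $\pd_1(w,q)$. The commutators are products of $\pd_1C$ with $w$, $\nabla w$, $q_1$ or $\nabla q_2$. They are absorbed by means of
\[
\|b\,\pd_1C\|\lesssim\|b\|^{1/2}\|\pd_1b\|^{1/2},
\]
which follows from \eqref{sob}. So \eqref{res} holds with the norms of $L$. The Paley--Wiener theorem now gives a causal solution with the required bounds on $\pd_tw$, $[\nabla w]$, $[q_1]$ and $\nabla q_2$.

\textbf{Step 3.} At each time, $(w,q_1)$ solves a stationary Stokes problem with force $\tilde f=f-\pd_tw-C\nabla q_2$. We claim that
\begin{equation}\label{ell}
\|(\nabla w,q_1)\|_W\lesssim\|(\nabla w,q_1)\|_L+\|\tilde f\|_L+\|(G,g)\|_W .
\end{equation}
For constant $C$, this is the classical local $H^2$ estimate for the traction problem \cite{ADN}, applied to $(w,q_1)$ and to $\pd_1(w,q_1)$. For variable $C$, localize to squares on which $C$ is nearly constant, and subtract from $w$ its mean on each square. Estimate first $(w,q_1)$ and then $\pd_1(w,q_1)$. Terms in which a derivative falls on $C$ are of lower order by \eqref{sob}. Summing over the squares gives \eqref{ell}.

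Multiplying \eqref{ell} by $\jt^{-1/2}$ and using \eqref{hardy} completes the estimate. The identity map is $(K,T)$-admissible for all $T$ with the same $K$, which gives the last assertion.
\end{proof}

\subsection{Stability over long times}
Let $(X^a,p^a)$ be given on $[0,ST]$, with $X^a(0)=\alpha$ and $u^a=\pd_tX^a$. Define
\[
\mathcal N(w,q)=\CF\Big(X^a+\int_0^tw,\ p^a+q\Big)-\CF(X^a,p^a),
\]
\[
\Fm(t)=\sum_{j=0,1}\Big(t\|(t\pd_t)^j(\nabla u^a,p^a)\|_M+t^{1/2}\|(t\pd_t)^ju^a\|_M\Big).
\]

\begin{prp}\label{prp:stab}
Suppose that $X^a(t)$ is $(K,T)$-admissible for every $t$, and that
\begin{equation}\label{mm}
\Fm(t)\le K'\big(\min\{t^{1/2},t^{-\delta}\}+(t/T)^{1/2}\big).
\end{equation}
There is $\beta=\beta(K,S)\in(0,\delta)$ such that the following holds with $\omega=T^{1-\beta}\jt^\beta$. The map $\mathcal N$ is a polynomial from $\omega^{-1}\EE$ to $\omega^{-1}\FF$, and $\mathcal N'(0)$ is invertible. The coefficients of $\mathcal N$ and the inverse are bounded in terms of $K,K',S$ only.

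If $T=1$, it suffices that \eqref{mm} hold after subtracting from $(u^a,p^a)$ an element of $\EE$ of norm at most $c(K,S)$.
\end{prp}

\begin{proof}
Let $\xi=\int_0^tw$ and $N=\|\omega(w,q)\|_\EE$.

\textbf{Step 1: the terms of $\mathcal N$.} The Cauchy--Schwarz inequality gives
\begin{equation}\label{xi}
\sup_t\|\nabla\xi\|_W+\|\nabla\xi\|_*\lesssim N .
\end{equation}
Put $b=\omega\nabla\xi/t$. Then $t\pd_tb=\omega\nabla w+O(|b|)$. Hardy's inequality and \eqref{hardy} give $\|b\|_\YY\lesssim N$. With $C^a=\cof\nabla X^a$ we have
\[
\mathcal N(w,q)=\CL_{C^a+\cof\nabla\xi}(w,q)+(-\dv G,\ Ge_2,\ \dv H),
\]
where
\[
G=(\Sigma_{C^a+\cof\nabla\xi}-\Sigma_{C^a})(u^a,p^a),\qquad H=(\cof\nabla\xi)^\ST u^a .
\]
The quantities $\omega G$ and $\omega\dv H$ are products of $b$, of $t(\nabla u^a,p^a)$, and of polynomials in $C^a$ and $\nabla\xi$. Moreover
\[
\|t(\nabla u^a,p^a)\|_*\lesssim\sup\Fm+\|\Fm\|_{L_2(dt/t)},
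\]
\[
\|\pd_t(\omega H)\|_\LL\lesssim\sup\Fm\cdot\big(\|t^{-1/2}\omega\nabla w\|_\LL+\|t^{-1/2}b\|_\LL\big).
\]
Lemma \ref{lem:mult} now bounds all coefficients of $\mathcal N$.

\textbf{Step 2: frozen coefficients.} Let $C=C^a(t_0)$. The difference $\CL_C(\omega w,\omega q)-\omega\CL_C(w,q)$ is the force $\omega'w$, and
\[
\|\omega'w\|_\LL\le\beta\|\omega w/t\|_\LL\le2\beta\|\pd_t(\omega w)\|_\LL .
\]
For small $\beta$, Lemma \ref{lem:mr} therefore holds in the weighted spaces, with a constant $K_1(K,S)$.

\textbf{Step 3: one time step.} Let $J=(t_0,t_1)$, and consider pairs $(w,q)$ that vanish before $t_0$. We claim that $\mathcal N'(0)-\CL_{C^a(t_0)}$ has norm less than $1/(2K_1)$ on such pairs in either of two cases:
\begin{enumerate}
\item[(i)] $\sup_J\Fm+\int_J\Fm\,dt/t$ is small;
\item[(ii)] $|J|/t_0$ is small.
\end{enumerate}
In both cases $\|C^a-C^a(t_0)\|_*$ is small on $J$. In case (i), the terms $G$ and $H$ are small by Step 1. In case (ii) they are small because
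\[
\|b\|_\YY+\|t^{-1/2}\omega\nabla w\|_\LL\lesssim(|J|/t_0)^{1/2}N,
\]
by the form of \eqref{hardy} based at $t_0$. If $T=1$, an additional element of $\EE$ changes the operator by at most $C(K,S)$ times its norm, by \eqref{xi} and Lemma \ref{lem:mult}.

\textbf{Step 4: iteration.} By \eqref{mm}, the intervals $(0,\theta)$ and $(1/\theta,\theta T)$ are of type (i) when $\theta$ is small. The rest of $(0,ST)$ splits into intervals of type (ii) whose number is bounded independently of $T$. Solve on these intervals successively. At each step, extend the solution found so far and subtract it, so that the remaining data vanish before $t_0$. This inverts $\mathcal N'(0)$ with the stated bound.
\end{proof}

\section{Solutions without gravity and surface tension}\label{s:sol}

Let $A$ be the Stokes operator on $\{w\in L_2:\dv w=0\}$ associated with the form $\frac12\|\mathbf D(w)\|^2$. It is self-adjoint and injective, and it commutes with translations in $\alpha_1$. Let $\CD_R$ be the space of solenoidal fields whose spectrum with respect to $A$, and whose frequencies $|\xi_1|$ in $\alpha_1$, lie in $[1/R,R]$. Put $\CD=\bigcup_R\CD_R$. For $u_0\in\CD$, the linear solution $u^L=e^{-tA}u_0$ and its pressure $p^L$ are smooth and decay exponentially in every $H^k$.

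In Sections \ref{s:sol}--\ref{s:ins}, a \emph{solution} is a pair $(X,p)$ with $\CF(X,p)=0$, $X(0)=\alpha$, $u_0\in\CD$, and
\[
(w,q):=(u-u^L,\ p-p^L)\in\EE .
\]
It satisfies the flat system $\CL_I(w,q)=(f-\dv G,\,Ge_2,\,\dv H)$ with
\begin{equation}\label{flat}
G=(\Sigma_I-\Sigma_C)(u,p^L+q_1),\quad f=-(C-I)\nabla q_2,\quad H=-(C-I)^\ST u .
\end{equation}
Testing any flat system with $\nabla\Delta_D^{-1}\phi$, $\phi\in C_0^\infty(\BH)$, gives
\begin{equation}\label{p4}
\|q\|_{L_4}\lesssim\|(\nabla w,G)\|_{L_4}+\|f-\pd_tH\|_{L_{4/3}} .
\end{equation}
For the data \eqref{flat}, the last norm is controlled because $C-I$ and $\nabla u$ lie in $L_4$.

We write $\CF_\nu$ for $\CF$ with the viscosity $1$ replaced by a complex number $\nu$ near $1$, and we then use $u^L=e^{-\nu tA}u_0$.

\subsection{Solutions on a bounded interval}

\begin{lem}\label{lem:fin}
Let $(X,p)$ be a solution on $[0,S]$ with $u_0\in\CD_R$. For complex $(\nu,\tilde u_0,h)$ near $(1,u_0,0)$ in $\mathbf C\times\CD_R\times\FF$, the equation $\CF_\nu=h$ with initial velocity $\tilde u_0$ has a unique nearby solution, which is holomorphic in these parameters. Moreover, for every $j$,
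\begin{equation}\label{reg}
\sup_{0<t\le S}\big(\|(t\pd_t)^j(u,\nabla u)\|_W+\|(t\pd_t)^jp\|_M\big)<\infty .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:adm}, the maps $X(t)$ are $(K,1)$-admissible. Smooth pairs are dense in $\EE$, so the last part of Proposition \ref{prp:stab} applies. The first assertion follows from the implicit function theorem.

Let $h=0$. On a short interval $(0,s)$ we have $\|C-I\|_*\lesssim s^{1/2}$, and the data \eqref{flat} have norm $\lesssim s^{1/2}(1+\|(w,q)\|_\EE)$. Lemma \ref{lem:mr} gives $\|(w,q)\|_\EE\lesssim s^{1/2}$. With \eqref{p4} and Lemma \ref{lem:M}(1), this yields
\begin{equation}\label{short}
\|(u,\nabla u)\|_{L_2(0,s;W)}+\|p\|_{L_2(0,s;M)}\lesssim s^{1/2}\qquad(0<s\le S),
\end{equation}
uniformly in the parameters.

For real $\nu\le1$ near $1$, the solution with parameters $(\nu,\nu u_0,0)$ is $(X(\nu t),\nu^2p(\nu t))$. Cauchy's estimates in $\nu$ therefore give \eqref{short} for $(t\pd_t)^j(u,p)$ as well. The Sobolev inequality on $(s/2,s)$ proves \eqref{reg}.
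\end{proof}

\subsection{Small solutions}

\begin{prp}\label{prp:small}
Let $V_0\in\CD$ and $d=A^{-1}V_0$. For small $\ep>0$ there is a solution $(X^V,p^V)$ on $[0,\infty)$ whose velocity $V$ has initial value $\ep V_0$. It satisfies $\|\jt^{1+\delta}(w,q)\|_\EE\lesssim\ep^2$ and, for every $j$,
\begin{equation}\label{decay}
\jt^{1/2}\|(t\pd_t)^jV\|_L+\jt\big(\|(t\pd_t)^j\nabla V\|_W+\|(t\pd_t)^jp^V\|_M\big)\lesssim\jt^{-\delta}.
\end{equation}
As $t\to\infty$, $\nabla X^V(t)$ converges to a limit $\nabla X_\infty$, and
\[
\|\nabla X_\infty-I-\ep\nabla d\|_W\lesssim\ep^2 .
\]
\end{prp}

\begin{proof}
Consider the flat system with data $f,G$ and $g=\dv H$. Suppose there is $\tilde G$ with $f-\dv G=-\dv\tilde G$ and $\tilde Ge_2=Ge_2$ on $\pd\BH$. Let $N$ be the sum of two quantities: the norms of $\jt^{1+\delta}(f,G,g,H)$ that occur in the definition of $\FF$, and the norm of $\jt^{1/2+\delta}(\tilde G,g,f-\pd_tH)$ in $L_2(L_{4/3})$. We claim that
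\begin{equation}\label{wlin}
\|\jt^{1+\delta}(w,q)\|_\EE+\|\jt^{1/2+\delta}q\|_{L_2(L_4)}\lesssim N .
\end{equation}

Let $\psi=e^{-tA}\psi_0$, with pressure $\pi$. The test used for \eqref{p4} gives $\|\pi\|\lesssim\|\nabla\psi\|$. The stationary $H^2$ estimate and scaling give $\|(\nabla^2\psi,\nabla\pi)\|\lesssim\|A\psi\|$. By Ladyzhenskaya's inequality,
\[
\|(\nabla\psi,\pi)\|_{L_4}\lesssim t^{-3/4}\|\psi_0\| .
\]
Test the equation for $w$ with $\psi(t-\cdot)$. The non-solenoidal part of $w$ is $\nabla\Delta_D^{-1}\dv H$, so
\[
\|w(t)\|\lesssim\|H(t)\|+\int_0^t(t-s)^{-3/4}\|(\tilde G,g)(s)\|_{L_{4/3}}\,ds .
\]
Split the integral at $t/2$. Since $0<\delta<1/4$, the inequalities of Young and Hardy give $\|\jt^\delta w\|_{L_2(L_2)}\lesssim N$.

Now apply Lemma \ref{lem:mr} to $\jt^{1+\delta}(w,q)$. The extra force is $O(\jt^\delta|w|)$. Step 1 of the proof of that lemma, which involves no $\pd_1$, bounds $\jt^{1/2+\delta}\nabla w$ in $L_2(L_2)$. Hence the extra force has norm $\lesssim N$ in $\LL$, and the full lemma applies. Together with \eqref{p4}, this proves \eqref{wlin}. The same proof works for complex $\nu$ near $1$, with the semigroup $e^{-\nu tA}$.

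For the data \eqref{flat}, take $\tilde G=(\Sigma_I-\Sigma_C)(u,p)$. Let $n$ be the left side of \eqref{wlin}. Then
\[
\sup_t\|C-I\|_W+\|C-I\|_*\lesssim\ep+n,\qquad
\|(\tilde G,g)\|_{L_{4/3}}\lesssim\|C-I\|\,\|(\nabla u,p)\|_{L_4}.
\]
So $N\lesssim(\ep+n)^2$ for small $\ep+n$, and the data are polynomial in the unknowns. The contraction principle gives a solution with $n\lesssim\ep^2$, holomorphic in $\nu$ and $\ep$.

As in Lemma \ref{lem:fin}, the same bounds follow for $(t\pd_t)^j(w,q)$. They imply \eqref{decay} for $t\ge1$, and \eqref{reg} covers $t\le1$. Finally, $\|\nabla w\|_{L_1(W)}\lesssim\ep^2$ and $\int_0^\infty u^L\,dt=\ep d$.
\end{proof}

From now on all real data are symmetric. Every construction commutes with the reflection, so the resulting solutions are symmetric too.

\section{Quasi-stationary flows}\label{s:qs}

Let $F_\lambda=\diag(\lambda,1/\lambda)$, and let $\Lambda\subset(0,\infty)$ be an interval containing $1$. A \emph{quasi-stationary flow} on $\Lambda$ issuing from $X_\infty$ is a family
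\[
\CX(\alpha,\lambda)=F_\lambda\alpha+\Xi(\alpha,\lambda),\qquad\CX(\cdot,1)=X_\infty,
\]
together with a function $\pi$, such that $(\nabla\Xi,\pi)\in C^\infty(\Lambda;W)$, $\det\nabla\CX=1$, and
\begin{equation}\label{QS}
\Sigma^\CX:=\Sigma_{\cof\nabla\CX}(\pd_\lambda\CX,\ \pi-2/\lambda)\quad\text{satisfies}\quad\dv\Sigma^\CX=0,\quad\Sigma^\CX e_2|_{\pd\BH}=0 .
\end{equation}
For $\Xi=0$ and $\pi=0$ the stress is $\Sigma^0=\diag(4\lambda^{-2},0)$.

\subsection{The invariant}
Identify $\BH$ with $\{\zeta\in\mathbf C:\im\zeta<0\}$. Let $\CA$ be the space of holomorphic functions in $H^2(\BH)$, and let $\CA_+=\{a\in\CA:\inf|1+a|>0\}$. Let $\Pi$ be the orthogonal projection of $L_2(\BH)$ onto the holomorphic functions. It commutes with $\pd_1$, so it maps $H^2(\BH)$ into $\CA$. It annihilates antiholomorphic functions. Define
\[
Q(a)=a+\Pi|a|^2 .
\]

\begin{lem}\label{lem:Q}
For $a\in\CA_+$, the real linear map $Q'(a)$ is an isomorphism of $\CA$.
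\end{lem}

\begin{proof}
We have $Q'(a)[(1+a)c]=\Pi(2|1+a|^2\re c)$. Its real scalar product with $c$ is $2\int|1+a|^2(\re c)^2$, and $2\|\re c\|^2=\|c\|^2$ for holomorphic $c$. The Lax--Milgram theorem gives invertibility in $L_2$. Regularity follows by applying $\pd_1$ twice, since the commutators are of lower order.
\end{proof}

\begin{lem}\label{lem:qs}
Let $X_\infty=f_1\circ m$, where $f_1'=1+a_1$ with $a_1\in\CA_+$, and $m$ is a bi-Lipschitz diffeomorphism of $\overline\BH$ with $\nabla m-I\in W$. Assume $\det\nabla X_\infty=1$. Let $a\in C^\infty(\Lambda;\CA_+)$ satisfy
\begin{equation}\label{cons}
a(1)=a_1,\qquad\lambda^2Q(a(\lambda))=Q(a_1).
\end{equation}
Then there is a quasi-stationary flow $\CX=f_\lambda\circ m_\lambda$ on $\Lambda$. Here $f_\lambda'=\lambda(1+a(\lambda))$, and the $m_\lambda$ are diffeomorphisms of $\overline\BH$ equal to $m$ on $\pd\BH$.
\end{lem}

\begin{proof}
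Let $f=f_\lambda$ be the primitive with $f_\lambda(0)=f_1(0)$. A dot denotes $\pd_\lambda$, and $y=\im\zeta$. Put $\rho=|f'|^2$ and $\gamma=\dot f'/f'$, so that $\dot\rho=2\rho\re\gamma$.

\textbf{Step 1: the velocity.} The real function $r=\dot\rho-2\lambda$ satisfies $\Pi r=\pd_\lambda(\lambda^2Q(a))=0$. Extend $r$ by zero and solve $\pd_{\bar\zeta}E_1=-r$ in $\mathbf C$ with $\nabla E_1\in L_2$. For $\im\zeta>0$, $\pd_\zeta E_1(\zeta)$ is a multiple of $\int r(\zeta')(\zeta'-\zeta)^{-2}$, which vanishes because $\Pi r=0$. So we may take $E_1=0$ in the upper half-plane. Then $E=4i\lambda y+E_1$ satisfies
\[
\pd_{\bar\zeta}E=-\dot\rho\ \text{ in }\BH,\qquad E=0\ \text{ on }\pd\BH .
\]
In the local coordinate $z=f(\zeta)$, define a complex velocity $v$ and a pressure by
\[
\bar v=\overline{\dot f}+\frac{E}{2f'},\qquad\mathfrak q=-2\re\gamma .
\]
A direct computation gives $\pd_zv=i\im\gamma$. Thus $\dv v=0$. Also $2\pd_zv-\mathfrak q=2\gamma$ is holomorphic, which is the equation $\Delta v=\nabla\mathfrak q$.

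On $\pd\BH$ we have $\pd_\zeta E=-\pd_{\bar\zeta}E=\dot\rho$, and hence $\pd_{\bar z}v=(f'/\overline{f'})\re\gamma$. The normal is $n=if'/|f'|$, so the traction $2(\pd_{\bar z}v)\bar n-\mathfrak qn$ vanishes.

\textbf{Step 2: the trajectories.} In the variable $\zeta$, the particles move with velocity $k=\bar E/(2\rho)$, which vanishes on $\pd\BH$. Let $m_\lambda$ be the flow of $k$ with $m_1=m$. Then $\CX=f_\lambda\circ m_\lambda$ preserves area and satisfies \eqref{QS}.

It remains to check regularity. Let $\CK$ be the algebra of functions $b$ with $(y\nabla)^jb\in H^2(\BH)$ for all $j$. By Cauchy's estimates $\CA\subset\CK$, so $r\in\CK$. Tangential differentiation, the equation for $E_1$, and interior estimates on discs of radius $|y|/2$ give $\nabla E_1\in\CK$. Hardy's inequality then gives $E_1/y\in\CK$. Hence $k/y+2i/\lambda$ and $\gamma-1/\lambda$ belong to $C^\infty(\Lambda;\CK)$, and $\pd_\lambda+k\cdot\nabla$ preserves that class.

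By \eqref{sob}, $\|b\circ m_\lambda\|_W\lesssim\|b\|_{H^2}(1+\|\nabla m_\lambda\|_M)$, with a constant depending on the bi-Lipschitz bounds of $m_\lambda$. Gronwall's inequality now shows that $\nabla m_\lambda-\diag(1,\lambda^{-2})$ is smooth in $\lambda$ with values in $W$. The same follows for $\nabla\Xi$ and $\pi$.
\end{proof}

\subsection{A self-overlapping family}
Call a map \emph{overlapping} if it takes the same value at two distinct points of $\BH$. For local diffeomorphisms, this property is stable under perturbations whose gradient is locally uniformly small.

\begin{lem}\label{lem:two}
There is an open set $\mathcal U\subset\CA$, containing the derivative of a symmetric map, with the following property. For each $b\in\mathcal U$ there is a smooth curve $a_\theta\in\CA_+$, $0\le\theta\le1$, with $a_0=0$ and $Q(a_\theta)=\theta b$, such that the primitive of $1+a_1$ is overlapping.
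\end{lem}

\begin{proof}
By Lemma \ref{lem:Q} and the implicit function theorem, it suffices to find one such $b$. Let $\ell$ be large, $\varpi=\ell+i$, and
\[
f(\zeta)=\zeta+\frac c{\zeta-\varpi}+\frac{\bar c}{\zeta+\bar\varpi},\qquad a=f'-1 .
\]
Then $f(-\bar\zeta)=-\overline{f(\zeta)}$. The reproducing kernel at $\zeta_0$ is $k_{\zeta_0}=-\pi^{-1}(\zeta-\bar\zeta_0)^{-2}$, and $\Pi(\overline{f'}k_{\zeta_0})=\overline{f'(\zeta_0)}k_{\zeta_0}$. Since $Q(a)=\Pi(\overline{f'}a)$, we obtain
\[
Q(a)=-\frac{\tau}{(\zeta-\varpi)^2}-\frac{\bar\tau}{(\zeta+\bar\varpi)^2},\qquad
\tau=c+\frac{|c|^2}4-\frac{c^2}{4\varpi^2}.
\]
For $0\le r\le4\ell$, let $c=2\varpi^2(1-\sqrt{1-r/\varpi^2})$. This solves $c-c^2/(4\varpi^2)=r$, and
\[
c=r(1+O(\ell^{-1})),\qquad dc/dr=1+O(\ell^{-1}).
\]
Thus $\tau=r+|c|^2/4$ is real and has positive derivative in $r$. So $Q(a)$ runs along a segment starting at $0$.

Suppose $f'(\zeta)=0$ with $\im\zeta\le0$. By symmetry we may assume $\re\zeta\ge0$. Then $|\zeta+\bar\varpi|\ge\ell$, so $(\zeta-\varpi)^2=r(1+O(\ell^{-1}))$. This gives $\im(\zeta-\varpi)=O(\ell^{-1/2})$, which contradicts $\im(\zeta-\varpi)\le-1$. Hence $a\in\CA_+$.

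For $r=4\ell$ we find $\re f(\ell-1)=-\ell+O(1)<0$, while $\re f\to+\infty$ as $\re\zeta\to+\infty$ on horizontal lines. So $\re f(\zeta_0)=0$ for some $\zeta_0\in\BH$ with $\re\zeta_0>0$. Then $f(-\bar\zeta_0)=f(\zeta_0)$.
\end{proof}

\subsection{Two choices of the small solution}

\begin{prp}\label{prp:choice}
Let $X_\infty$ be as in Proposition \ref{prp:small}.
\begin{enumerate}
\item There is $V_0\in\CD$ such that, for all small $\ep$, a quasi-stationary flow issuing from $X_\infty$ exists on $[\sqrt\ep,\infty)$, and $\CX(\cdot,\sqrt\ep)$ is overlapping.
\item For each $\lambda_*\in(0,1)$ there is $V_0\in\CD$ such that, for all small $\ep$, such a flow exists on $[\lambda_*,\infty)$ and satisfies $|\pd_1\CX(0,\lambda)|\le(1-2\ep)\lambda$.
\end{enumerate}
\end{prp}

\begin{proof}
\textbf{Step 1: conformal coordinates.} The problem $\pd_{\bar\alpha}v=\phi$, $\im v|_{\pd\BH}=0$, $v(0)=0$, is solved by reflection. Tangential differentiation and the equation give $\|\nabla v\|_W\lesssim\|\phi\|_W$. A Neumann series therefore produces a diffeomorphism $m=\alpha+v$ of $\overline\BH$ with the same Beltrami coefficient as $X_\infty$. Then $X_\infty=f_1\circ m$ with $f_1$ holomorphic.

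Let $h$ be the decaying holomorphic function with $\im h=d_2$ on $\pd\BH$. To first order in $\ep$ we have $v=\ep(d-h)+\text{const}$. With $a_1=f_1'-1$, it follows that
\[
\nabla m=I+\ep\nabla(d-h)+O(\ep^2),\qquad a_1\circ m=\ep h'+O(\ep^2)
\]
in $W$. For holomorphic $b$ we have $\|b\|_{H^2}\lesssim\|b\circ m\|_W$, because $b'$ and $b''$ are determined by tangential derivatives. Also $h'\circ m\to h'$ in $W$ as $\ep\to0$. Hence
\begin{equation}\label{a1}
a_1=\ep h'+o(\ep),\qquad Q(a_1)=\ep h'+o(\ep)\qquad\text{in }\CA .
\end{equation}

\textbf{Step 2: the trace of $d$.} Take any symmetric boundary field whose Fourier transform lies in $C_0^\infty(\BR\setminus\{0\})$. By means of a stream function, extend it to a solenoidal $d^0\in H^\infty$ with the same frequencies. The fields $d=1_{[1/R,R]}(A)d^0$ converge to $d^0$ in $H^1$ as $R\to\infty$. Their traces are band limited, so they converge in every $H^k$. Moreover $V_0=Ad\in\CD$. Thus the trace of $d$ can be prescribed up to an arbitrarily small error.

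\textbf{Step 3.} For (1), choose $d$ with $h'\in\mathcal U$. By \eqref{a1}, $b=Q(a_1)/\ep\in\mathcal U$ for small $\ep$. Since $Q$ is injective near $0$, the curve of Lemma \ref{lem:two} passes through this $a_1$ at $\theta=\ep$. Reparametrizing it by $\theta=\ep/\lambda^2$ solves \eqref{cons}, and Lemma \ref{lem:qs} applies.

For (2), choose $d$ with $\pd_1d_1(0)\le-3$ and $\|h'\|_{H^2}\le c\lambda_*^2$, where $c$ is a small absolute constant. For small $\ep$, \eqref{cons} has a solution on $[\lambda_*,\infty)$ with $\|a(\lambda)\|_{H^2}\le2c\ep$. Then
\[
|\pd_1\CX(0,\lambda)|=\lambda\,|1+a(\lambda)(0)|\,|\pd_1m(0)|\le\lambda\big(1-3\ep+O(c\ep)\big),
\]
which proves (2).
\end{proof}

\section{Insertion of a small solution}\label{s:ins}

Let $(Y,P)$ be a symmetric solution on $[0,S]$, with velocity $U$ and initial velocity $U_0$. Its \emph{stretch} is $\lambda(s)=\pd_1Y_1(0,s)>0$. Symmetry, incompressibility and the boundary condition give
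\begin{equation}\label{origin}
\nabla Y(0,s)=F_{\lambda(s)},\qquad P(0,s)=-2\lambda'(s)/\lambda(s).
\end{equation}
By \eqref{reg}, every $(s\pd_s)^j\lambda'$ is bounded.

\begin{prp}\label{prp:ins}
Let $X^V$ be as in Proposition \ref{prp:small}. Suppose that a quasi-stationary flow $\CX$ issuing from $X_\infty$ exists on an interval containing $\lambda([0,S])$. For every $\epsilon>0$ there are arbitrarily large $T$ and solutions $X$ on $[0,ST]$ such that
\[
u_0=T^{-1/2}U_0(\cdot/\sqrt T)+\ep V_0,\qquad
\sup_{|\alpha|\le1/\epsilon}|\nabla X(\alpha,ST)-\nabla\CX(\alpha,\lambda(S))|\le\epsilon .
\]
\end{prp}

\begin{proof}
\textbf{Step 1: an approximate solution.} The pair
\[
Y_T=\sqrt T\,Y(\alpha/\sqrt T,t/T),\qquad P_T=T^{-1}P(\alpha/\sqrt T,t/T)
\]
is a solution; call its velocity $U_T$. Let $\Xi^R$ be the truncation of $\Xi$ from Lemma \ref{lem:M}(3). Let $\varrho_R\to0$ be the distance between $\nabla\Xi^R$ and $\nabla\Xi$ in $C^3(\lambda([0,S]);W)$. Let $\chi(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Evaluating $\lambda$ and $\lambda'$ at $s=t/T$, put
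\[
Z=\chi\,\big(\Xi^R(\lambda)-\Xi^R(1)\big),\qquad p^Z=\chi T^{-1}\lambda'\pi(\lambda),\qquad\xi^V=X^V-\alpha,
\]
\[
X^a=Y_T+\xi^V+Z,\qquad p^a=P_T+p^V+p^Z .
\]
Constants denoted by $C_R$ may depend on $R$; all others are independent of $R$ and $T$. We choose $R$ first and $T$ afterwards.

The matrices $B=\nabla\xi^V+\nabla Z$ stay in a compact subset of $W$ that does not depend on $R$ or $T$. For $j\le2$,
\[
\|(t\pd_t)^j(\nabla\pd_tZ,p^Z)\|_W\lesssim1/T,\qquad\|(t\pd_t)^j\pd_tZ\|_W\le C_R/T .
\]
With \eqref{reg} and \eqref{decay}, this gives \eqref{mm} for large $T$, with $K'$ independent of $R$.

We shall prove that, for each $\beta\in(0,\delta)$,
\begin{equation}\label{resid}
\limsup_{T\to\infty}\|\omega\,\CF(X^a,p^a)\|_\FF\lesssim\varrho_R .
\end{equation}

\textbf{Step 2: the stress.} Write $\Sigma_{\cof F}(w,q)=\Phi(F)[\nabla w,q]$, where $\Phi$ is a polynomial. The equations for $Y_T$ and $X^V$, together with \eqref{QS}, show that the first two components of $\CF(X^a,p^a)$ are
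\[
\pd_t^2Z-\dv(G_1+G_2)\qquad\text{and}\qquad(G_1+G_2)e_2,
\]
where
\begin{align*}
G_1={}&\big(\Phi(\nabla X^a)-\Phi(\nabla Y_T)\big)[\nabla U_T,P_T]+\Phi(\nabla X^a)[\nabla\pd_tZ,p^Z]\\
&-\chi T^{-1}\lambda'(\Sigma^\CX-\Sigma^0),\\
G_2={}&\big(\Phi(\nabla X^a)-\Phi(\nabla X^V)\big)[\nabla V,p^V].
\end{align*}

For $j\le1$ we have $T\|(t\pd_t)^jG_1\|_W\lesssim\min\{t,1\}$. Fix $s>0$ and let $t=sT$, $T\to\infty$. Then $B$ tends to $\nabla\Xi(\lambda(s))+O(\varrho_R)$ in $W$, and $t\nabla V\to0$. By Lemma \ref{lem:M}(2), wherever the factors $\nabla Y_T$, $T\nabla U_T$ and $TP_T$ multiply an element of $W$, they may be replaced in the limit by their values at the origin. The same is true of their derivatives under $t\pd_t$. By \eqref{origin} and the definition of $\Sigma^\CX$, the three terms of $TG_1$ then cancel up to $O(\varrho_R)$:
\[
\limsup_{T\to\infty}T\|((t\pd_t)^jG_1)(sT)\|_W\lesssim\varrho_R\qquad(j\le1).
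\]
The function $s^\beta$ belongs to $L_2((0,S),ds/s)$. So \eqref{hardy} and dominated convergence give $\limsup\|\omega G_1\|_\YY\lesssim\varrho_R$.

Next, let $D=\Phi(\nabla X^a)-\Phi(\nabla X^V)$. Both $D$ and $t\pd_tD$ are $O(t/T)$ in $M$. Since $\beta<\delta$,
\[
\|\omega\jt^{-1-\delta}D\|_*\lesssim T^{-\beta}.
\]
By Proposition \ref{prp:small} and Lemma \ref{lem:mult}, the contribution of $G_2$ to \eqref{resid} is $O(T^{-\beta})$. Here the part $q_2$ of $p^V$ is treated as a force, and the smooth linear part of $(V,p^V)$ is estimated by \eqref{hardy}. Finally, $\pd_t^2Z$ vanishes for $t\le1$ and is at most $C_R/(tT)$ in $L$. It contributes $C_RT^{-\beta}$.

\textbf{Step 3: the constraint.} The third component of $\CF(X^a,p^a)$ is
\[
g=\pd_t\det\nabla X^a=\cof\nabla U_T:B+\cof\nabla X^a:\nabla\pd_tZ+\cof(\nabla X^a-\nabla X^V):\nabla V .
\]
The last term is estimated like $G_2$. The first two are estimated like $G_1$, and the cancellation now comes from $\det\nabla\CX=1$. Moreover $g=\dv H$ with
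\[
H=\pd_t\Big(\cof(\nabla Y_T-I)^\ST\xi^V+\cof\big(\nabla Y_T+\nabla\xi^V+\tfrac12\nabla Z\big)^\ST Z\Big).
\]
By \eqref{decay}, $\|\xi^V\|_L\lesssim\min\{t,t^{1/2-\delta}\}$. Hence
\[
\|H\|_L+\|t\pd_tH\|_L\le C_RT^{-1}\min\{t,t^{1/2-\delta}\},
\]
and therefore $\|\pd_t(\omega H)\|_\LL\le C_RT^{-\beta}$. This proves \eqref{resid}.

\textbf{Step 4: the exact solution.} As in \eqref{xi}, $\|g\|_{L_1(W)}\lesssim\|\omega g\|_\YY$. Using Step 3 with $\beta=\delta/2$, we get $\det\nabla X^a\ge1/2$ for large $R$ and $T$. By Lemma \ref{lem:adm}, every $X^a(t)$ is then $(K,T)$-admissible, with $K$ independent of $R$ and $T$.

Take $\beta$ from Proposition \ref{prp:stab}. By \eqref{resid} and the contraction principle, the equation $\mathcal N(w,q)=-\CF(X^a,p^a)$ has a solution of weighted norm $O(\varrho_R)$ when $R$ and then $T$ are large. Put $X=X^a+\int_0^tw$. This is a solution with the stated initial velocity. By \eqref{xi}, $\nabla X-\nabla X^a=O(\varrho_R)$ uniformly. Finally, $\nabla X^a(ST)$ converges locally uniformly to $\nabla\CX(\lambda(S))+O(\varrho_R)$. A large $R$ completes the proof.
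\end{proof}

For large $T$, the two summands of $u_0$ have disjoint frequencies in $\alpha_1$. Since the dilation preserves the $L_2$ norm,
\begin{equation}\label{orth}
\|u_0\|^2=\|U_0\|^2+\ep^2\|V_0\|^2 .
\end{equation}

\section{Proof of Theorem \ref{thm:lag}}

\textbf{Step 1: strong compression.} Fix $V_0'$ and $\ep'$ as in Proposition \ref{prp:choice}(1), with $\ep'\|V_0'\|\le\ep_0/2$. Put $\lambda_*=\sqrt{\ep'}$. For this $\lambda_*$, take $V_0$ and a small $\ep$ as in Proposition \ref{prp:choice}(2).

Start with the solution at rest. Suppose we have a symmetric solution whose stretch exceeds $\lambda_*$ at all times and is at most $(1-\ep)^n$ at the final time. Insert the small solution with data $\ep V_0$ by Proposition \ref{prp:ins}. The new solution has final stretch at most $(1-\ep)^{n+1}$. If its stretch reaches $\lambda_*$, we stop at the first such time. Otherwise we repeat the step.

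After at most $1+\ep^{-1}\log(1/\lambda_*)$ steps, we obtain a solution on some interval $[0,S]$ with $\lambda\ge\lambda_*$ and $\lambda(S)=\lambda_*$. By \eqref{orth}, its initial velocity satisfies
\[
\|U_0\|^2\le\big(\ep^2+\ep\log(1/\lambda_*)\big)\|V_0\|^2\le\ep_0^2/4
\]
if $\ep$ was chosen small enough.

\textbf{Step 2: overlap.} Insert into this solution the small solution with data $\ep'V_0'$. The map $\CX(\cdot,\lambda_*)$ is overlapping, and this property is stable. We obtain a solution $X^0$ of $\CF=0$ on an interval, again denoted by $[0,S]$, such that $X^0(\cdot,S)$ is overlapping. Its initial velocity $u_0\in\CD$ satisfies $\|u_0\|\le\ep_0$.

\textbf{Step 3: small gravity and surface tension.} Put $\xi=X-\alpha$ and $\tau(b)=b/\sqrt{b\cdot b}$. System \eqref{LNS} reads $\CF(X,p)=h(X)$, where
\[
h(X)=(0,Ge_2,0),\qquad G=c_\sigma\,\tau'(\pd_1X)\pd_1^2\xi\otimes e_2-c_g\xi_2C .
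\]
Taking $f=\dv G$ shows that $\|h(X)\|_\FF\lesssim\|G\|_\YY$. The term $\pd_1^2\xi$ loses one tangential derivative. We recover it by analyticity.

Let $b$ be a function whose translates $b(\cdot+ye_1)$ extend holomorphically in $y$. Write $\|b\|_{\rho,t}$ for the supremum over complex $|y|\le\rho$ of their norms on $(0,t)$, taken in $\EE$, $\FF$ or $\YY$ as appropriate. For small $\rho_0$ define
\[
r(\rho,t)=\rho_0\Big(1-\frac t{2S}\Big)-\rho,\qquad
\tn b=\sup_{t\le S,\ r>0}\big(\|b\|_{\rho,t}+r^{1/2}\|\pd_1b\|_{\rho,t}\big).
\]

Let $\mathcal S(h)=(w,q)$ describe the solution of $\CF=h$ with initial velocity $u_0$, given by Lemma \ref{lem:fin}. The solution operator is holomorphic, causal, and commutes with translations. The translates of $u_0\in\CD_R$ are entire in $y$. By the chain rule, $\mathcal S$ is therefore bounded and Lipschitz for $\tn\cdot$ on a small ball, if $\rho_0$ is small. By Lemma \ref{lem:mult}, the factors $\tau'(\pd_1X)$ and $C$ are multipliers for $\tn\cdot$, and they depend on $h$ in a Lipschitz way.

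For $b\in\YY$, Minkowski's inequality gives
\[
\Big\|\int_0^\cdot b\Big\|_{\rho,t}\lesssim\int_0^t\|b\|_{\rho,t'}\,dt' .
\]
Cauchy's estimate gives $\|\pd_1^2b\|_{\rho,t'}\lesssim r(\rho,t')^{-3/2}\tn b$. Since
\[
\int_0^tr(\rho,t')^{-1/2}dt'\lesssim1,\qquad\int_0^tr(\rho,t')^{-3/2}dt'\lesssim r(\rho,t)^{-1/2},
\]
we conclude that $\tn{\int_0^\cdot\pd_1b}\lesssim\tn b$. Apply this with $b=\pd_1w$; the contribution of $u^L$ is smooth and entire. It follows that the map $h\mapsto h(X)$, with $X$ determined by $\mathcal S(h)$, has size and Lipschitz constant $O(c_\sigma+c_g)$ on the ball.

For small $c_\sigma$ and $c_g$ this map has a fixed point, which is real. It gives a solution of \eqref{LNS} that is analytic in $\alpha_1$ and hence satisfies (1). Since $\nabla X-\nabla X^0=O(c_\sigma+c_g)$ uniformly, it also satisfies (2).

\textbf{Step 4: scaling.} Let $c_\sigma$ and $c_g$ be arbitrary. For small $\varrho>0$, Step 3 provides a solution $X$ with the coefficients $\varrho c_\sigma$ and $\varrho^3c_g$. Then $\varrho X(\alpha/\varrho,t/\varrho^2)$ solves \eqref{LNS} with the given coefficients on $[0,\varrho^2S]$. Its initial velocity $\varrho^{-1}u_0(\cdot/\varrho)$ has the same $L_2$ norm as $u_0$. Taking $\varrho^2S<\ep_0$ proves the theorem. \qed

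\section{Proof of Theorem \ref{thm:orig}}

We may assume $\mu=1$. Let $X$ be given by Theorem \ref{thm:lag}. Then $X-\alpha$ and $\nabla X-I$ are continuous in $t$ with values in $W$, and $\det\nabla X=1$. So the maps $X(\cdot,t)$ are injective on half-discs and discs of a fixed radius, and they approach the identity uniformly at infinity. Consequently the set of times at which $X(\cdot,t)$ fails to be injective on $\overline\BH$ is closed. This set contains $S$ and does not contain $0$. Let $T_*$ be its least element.

For $t<T_*$ put
\[
\Omega(t)=X(\BH,t),\qquad v=u\circ X^{-1},\qquad\mathfrak q=p\circ X^{-1}.
\]
This solves \eqref{NS}--\eqref{IC}. Assertions (1) and (2) follow from Theorem \ref{thm:lag}(1) and from $|\pd_1X|\gtrsim1$. For the same reasons, $\Gamma(t)$ converges smoothly to the immersed curve $X(\pd\BH,T_*)$.

The map $X(\cdot,T_*)$ is not overlapping, for otherwise $X(\cdot,t)$ would be overlapping at slightly earlier times. Let $\alpha\ne\alpha'$ be points of $\overline\BH$ with the same image at time $T_*$. If one of them were interior, its neighbourhoods would cover a full neighbourhood of that image, and the map would be overlapping. So both lie on $\pd\BH$. The images of small open half-discs around $\alpha$ and $\alpha'$ are disjoint. This forces the two normals to be opposite, which proves (3). \qed

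\end{document}
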